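\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{df}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\def\endproof{$\hfill \square$}

\begin{document}
\title{A gap in the wild ramification of covers and differential criteria for good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.} We consider a smooth projective scheme $X$ over a complete discrete valuation ring of mixed characteristic $(0,p)$, with uniformizer $\pi$ and absolute ramification index $e$. We prove that a finite cover of the geometric generic fibre of $X$, \'etale outside a relative normal crossings divisor, has good reduction as soon as it splits over a generic open disc of radius $|\pi|$. Nothing is assumed about the Galois group or the field of definition of the cover, and the radius $|\pi|$ is optimal. For $e\le p-1$ we deduce that a connection with finite monodromy is $p$-integral if and only if its monodromy cover has good reduction. This is false for every $e\ge p$. For $e\le p-1$ we also show that an abelian scheme over the generic fibre extends to $X$ if and only if one of its fibres has good reduction and its Gauss--Manin connection is $p$-integral.

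\bigskip\noindent
{\bf Key words}: \'etale covers, good reduction, radius of convergence, Frobenius lifts, $p$-curvature, abelian schemes.

\bigskip\noindent
{\bf MSC 2020:} 11G10, 12H25, 14G20, 14G22, 14H30, 14K15.

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$ and $K$ is an extension of $W(k)[1/p]$ of finite degree $e$, with ring of integers $O$ and uniformizer $\pi$. We fix an algebraic closure $\bar K$ and its absolute value. The letter $K_1$ stands for a finite extension of $K$, and $O_1$ for its ring of integers.

Let $X$ be a smooth projective $O$-scheme with connected fibres of dimension $d\ge1$. Let $D\subset X$ be a relative divisor with strict normal crossings, possibly empty. We put $U=X\setminus D$ and we write $\eta$ for the generic point of $X_k$. By a {\it cover} we mean a finite \'etale morphism $Y\to U_{\bar K}$.

\begin{df}\label{D1}
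A cover has good reduction if, for some $K_1$, it comes from a finite \'etale scheme over $U_{O_1}$. A vector bundle with integrable connection on $U_{\bar K}$ is integral if, for some $K_1$, it has a rational basis in which the connection matrix is regular at the point $\eta$ of $X_{O_1}$.
\end{df}

The problem of recognizing the covers with good reduction goes back to Grothendieck, who showed that Galois covers of degree prime to $p$ are among them (\cite{SGA1}, Expos\'es X and XIII). For covers of $\mathbb P^1$ with three branch points there are criteria of Raynaud \cite{Ra}, when $p^2$ does not divide the order of the Galois group, and of Obus \cite{Ob}, when its Sylow $p$-subgroups are cyclic. These also require a field of definition of the cover with small ramification.

If $f:Y\to U_{\bar K}$ has good reduction, then the connection $f_*\mathcal O_Y$ is integral. We ask for the converse: {\it does the differential equation of a cover detect its good reduction?} We determine exactly for which $e$ the answer is yes, for all Galois groups and all fields of definition. As far as we know, the question was open already for three branch points. The answer depends on the following invariant, which was studied by Dwork and Robba \cite{DR}.

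Let $\Omega$ be a complete, algebraically closed extension of $\bar K$ and let $x\in U(O_\Omega)$. \'Etale coordinates identify the residue class of $x$ with the open unit polydisc centred at $x$. For $0<r\le 1$ let $B(x,r)$ be the open polydisc of radius $r$ in it; this does not depend on the coordinates. We call $x$ {\it generic} if its reduction lies over $\eta$.

\begin{df}\label{D2}
The generic radius $\rho(Y)$ of a cover $Y$ is the largest $r\le1$ such that, for a generic point $x$, the cover $Y$ splits over $B(x,r)$ into disjoint copies of $B(x,r)$.
\end{df}

Thus $\rho(Y)$ is the radius of convergence of the algebraic functions on $Y$ at a generic point. It measures the part of the wild ramification along $X_k$ that no extension of $K$ can remove. The central result of the paper says that this part is never small. Its proof occupies Section \ref{S3} and Subsection \ref{S41}.

\begin{thm}\label{T1}
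Let $Y$ be a cover. Then either $Y$ has good reduction and $\rho(Y)=1$, or $\rho(Y)<|\pi|$.
\end{thm}

Here $\pi$ is a uniformizer for the base $(X,D)$, not for the field of definition of $Y$. So every cover of $\mathbb P^1\setminus\{0,1,\infty\}$ with bad reduction has $\rho(Y)<|p|$. For Galois groups of order exactly divisible by $p$, Wewers \cite{We} proved the finer statement that such a cover degenerates to a $\mu_p$-torsor above $\eta$. In terms of differents, Theorem \ref{T1} gives the following.

\begin{cor}\label{C1}
Let $d=1$ and let $Y$ be a Galois cover with bad reduction. For $K_1$ large, let $\delta$ generate the different of the normalization of $X_{O_1}$ in $Y$ at a point above $\eta$. Then $|\delta|<|\pi|^{(p-1)/p}$.
\end{cor}

A connection with {\it finite monodromy} is one of the form $E=(f_*\mathcal O_Y\otimes V)^G$, where $f:Y\to U_{\bar K}$ is a connected Galois cover with group $G$ and $V$ is a faithful representation of $G$ over $\bar K$. We call $Y$ its {\it monodromy cover}. The next two statements are proved in Subsection \ref{S42}.

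\begin{thm}\label{T2}
Suppose that $e\le p-1$. A connection with finite monodromy on $U_{\bar K}$ is integral if and only if its monodromy cover has good reduction. In this case its reduction, in any basis as in Definition \ref{D1}, has nilpotent $p$-curvature.
\end{thm}

\begin{cor}\label{C2}
Let $y'=A(t)y$ be a linear differential system over $\bar{\mathbb Q}(t)$. Suppose that all its solutions are algebraic and are unramified outside a finite set $S\subset\mathbb P^1(F)$, where $F$ is a number field. Let $v$ be a place of $\bar{\mathbb Q}$ above $p$ at which $F$ has ramification index at most $p-1$, the points of $S$ remain distinct, and the entries of $A$ have Gauss norm at most $1$. Then the cover defined by the solutions has good reduction at $v$, and the system has nilpotent $p$-curvature modulo $v$.
\end{cor}

For $S=\{0,1,\infty\}$ the only condition is the one on the Gauss norm, and $p=2$ is allowed. It is classical that a system with algebraic solutions has zero $p$-curvature for almost all $p$ (see \cite{Ka}), but the excluded primes are described through the solutions or their Galois group. In Corollary \ref{C2} they can be read from the equation. One cannot replace ``nilpotent'' by ``zero'', as the system $y_1'=t^{p-1}y_2$, $y_2'=0$ shows.

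In Section \ref{S5} we apply Theorem \ref{T1} to connections with infinite monodromy and obtain a differential form of the N\'eron--Ogg--Shafarevich criterion.

\begin{thm}\label{T3}
Suppose that $e\le p-1$. Let $A$ be an abelian scheme over $U_K$ and let $u\in U(O)$. Then $A$ extends to an abelian scheme over $U$ if and only if the fibre $A_u$ has good reduction and the Gauss--Manin connection on $H^1_{\rm dR}(A/U_K)$ is integral.
\end{thm}

For other results which propagate good reduction from fibres to families we refer to \cite{Du} and \cite{Ga}. We do not prove an analogue of Theorem \ref{T3} for Gauss--Manin connections in higher degree.

Proposition \ref{P4} shows that for each $e$ the radius $|\pi|$ in Theorem \ref{T1} cannot be lowered, and that the equivalence in Theorem \ref{T2} fails for each $e\ge p$.

The proof of Theorem \ref{T1} runs as follows. A cover with $\rho(Y)>|\pi|$ can be pulled back by the Frobenius of $X_k$, although this morphism lifts only locally. The pull back has the same degree and has radius $\rho(Y)^{1/p}$. As there are finitely many covers of a given degree, we get $\rho(Y)=1$. The effect of Frobenius on radii is familiar from $p$-adic differential equations \cite{CD}, and Esnault and Groechenig \cite{EG} combined Frobenius with a finiteness statement in their study of rigid connections. If $\rho(Y)=|\pi|$, the local pull backs no longer glue. We show that they glue after a wildly ramified change of the base curve. This case is the one needed for $e=p-1$. The way in which we compare a cover with its translates comes from the ramification theory of Abbes and Saito \cite{AS}. The last step in the proof of Theorem \ref{T3} is the purity theorem of Vasiu and Zink \cite{VZ}.

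Section \ref{S2} collects the facts on Taylor expansions that we need. Section \ref{S3} treats proper curves. Section \ref{S4} contains the general case, the results on connections, and the examples. Section \ref{S5} deals with abelian schemes.

\section{Preliminaries}\label{S2}

Let $Y$ be a cover, with a model over $K_1$. The {\it Gauss ring} $\mathcal O$ of $X_{O_1}$ is the completion of its local ring at $\eta$, and the {\it Gauss field} $L$ is the field of fractions of $\mathcal O$. By Zariski--Nagata purity, $Y$ has good reduction if and only if, for $K_1$ large, it splits over a finite unramified extension of $L$. Here and below, unramified includes that the extension of residue fields is separable.

Let $\Spf R$ be a non-empty affine open of the formal completion of $U_{O_1}$, with \'etale coordinates $t_1,\ldots,t_d$. Let $B$ be the finite \'etale $R[1/p]$-algebra defined by $Y$, with its supremum norm. For a multi-index $i$ the operator $\partial^{[i]}=\partial^i/i!$ acts on $R$ and on $B$, and
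\begin{equation}\label{taylor}
b\longmapsto \sum_i(\partial^{[i]}b)\,z^i
\end{equation}
is a ring homomorphism $B\to B[[z_1,\ldots,z_d]]$. The first lemma is a form of Dwork's transfer principle.

\begin{lemma}\label{L1}
For $0<r\le1$ the following are equivalent:

\medskip
{\bf (a)} $Y$ splits over $B(x,r)$ for one generic point $x$;

{\bf (b)} $|\partial^{[i]}b|\,r^{|i|}\le|b|$ for all $b\in B$ and all $i$;

{\bf (c)} $Y$ splits over $B(x,r)$ for every $O_\Omega$-valued point $x$ of $\Spf R$.
\end{lemma}
{\bf Proof.} The formal section of $Y$ through a point $y$ above $x$ is obtained by evaluating the coefficients of (\ref{taylor}) at $y$. The cover splits over $B(x,r)$ exactly when all these series converge there. Hence (b) implies (c), and (c) trivially implies (a).

If $x$ is generic, then $|a|=|a(x)|$ for $a\in R[1/p]$. Applying this to the coefficients of characteristic polynomials, we get $|b|=\max_y|b(y)|$ for $b\in B$, where $y$ runs over the points above $x$. Under (a), each section turns $b$ into an analytic function on $B(x,r)$ that is bounded by $|b|$. The Cauchy inequalities give (b).\endproof

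\medskip
In particular $\rho(Y)$ does not depend on the generic point, and $Y$ splits over $B(x,\rho(Y))$ for all $x\in U(O_\Omega)$. So the generic radius cannot decrease under pull back by a morphism of smooth $O$-schemes. It is unchanged if the morphism is \'etale at the generic point of the special fibre, and also if $k$ is enlarged.

\begin{lemma}\label{L2}
Let $\mathcal O'$ be a complete discrete valuation ring of mixed characteristic, with uniformizer $\varpi$ and residue field $\kappa$. Let $T$ be a regular noetherian flat $\mathcal O'$-scheme whose special fibre $T_0$ is a smooth irreducible $\kappa$-variety, and let $s\in T_0(\kappa)$. Let $I\to T[1/p]$ be a finite \'etale morphism which has a section over $\hat{\mathcal O}_{T,s}[1/p]$. Then there is a dense open $T_1\subset T_0$ with the following property: if $c\in T(\mathcal O')$ specializes into $T_1$, then $c^*I$ has a point over a finite unramified extension of $\mathcal O'[1/p]$.
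\end{lemma}
{\bf Proof.} Let $\tilde I$ be the normalization of $T$ in $I$; it is finite over $T$. The ring $S=\hat{\mathcal O}_{T,s}$ is normal, so the section extends to a morphism $\Spec S\to\tilde I$. Let $w$ be the image of the prime ideal $\varpi S$. It lies above the generic point $\theta$ of $T_0$, and we have extensions of discrete valuation rings
$$\mathcal O_{T,\theta}\subset\mathcal O_{\tilde I,w}\subset S_{(\varpi)}.$$
The element $\varpi$ is a uniformizer of the last ring, hence of all three. The residue field of the last ring is the field of fractions of $\hat{\mathcal O}_{T_0,s}$, which is separable over $\kappa(T_0)$ because $T_0$ is excellent. Therefore $\tilde I\to T$ is \'etale at $w$.

Let $T_1$ be the intersection of $T_0$ with the image of the \'etale locus of $\tilde I\to T$. If $c$ specializes into $T_1$, the pull back of this locus by $c$ is an \'etale $\mathcal O'$-scheme with non-empty special fibre. The lemma follows.\endproof

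\begin{prop}\label{P1}
A cover $Y$ has good reduction if and only if $\rho(Y)=1$.
\end{prop}
{\bf Proof.} Good reduction implies $\rho(Y)=1$ by Hensel's lemma. Conversely, let $\rho(Y)=1$. Take $T=\Spec\mathcal O\times_{O_1}U_{O_1}$ and $I=\Isom({\rm pr}_1^*Y,{\rm pr}_2^*Y)$, and let $s$ be the diagonal point of the special fibre. Then $\hat{\mathcal O}_{T,s}=\mathcal O[[z_1,\ldots,z_d]]$.

By Lemma \ref{L1} the series (\ref{taylor}) have bounded coefficients. So they define a homomorphism ${\rm pr}_2^*B\to{\rm pr}_1^*B$ of finite \'etale algebras over the domain $\hat{\mathcal O}_{T,s}[1/p]$. It is the identity at $z=0$ and hence an isomorphism.

As $U(k)$ is dense in $T_0$, Lemma \ref{L2} yields a point $c\in U(O_1)$ such that $Y$ becomes isomorphic to the constant cover $Y_c$ over an unramified extension of $L$. It remains to enlarge $K_1$ so that $Y_c$ splits.\endproof

\begin{lemma}\label{L3}
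Let $d=1$ and $\rho(Y)>|p|^{p/(p-1)}$. Then the ramification indices of $Y$ above $D_{\bar K}$ are prime to $p$.
\end{lemma}
{\bf Proof.} Let now $\Spf R$ be a formal affine neighbourhood in $X_{O_1}$ of a point of $D_k$, with a coordinate $t$ that defines $D$. Let $B$ be the normalization of $R[1/p]$ in $Y$. The derivation $t\partial$ preserves $B$, and so do the operators $\binom{t\partial}{i}=t^i\partial^{[i]}$. The norm of $B$ is computed above a generic point. Thus Lemma \ref{L1} shows that $\binom{t\partial}{i}$ has norm at most $\rho(Y)^{-i}$.

Let $\mathfrak n\subset B$ be a maximal ideal above $t=0$, with ramification index $N$. Then $t\partial$ acts on the Banach subquotient $\mathfrak n/\mathfrak n^2$ as $1/N$. Hence $|\binom{1/N}{i}|\le\rho(Y)^{-i}$ for all $i$. If $p$ divides $N$, the left side equals $|N|^{-i}|i!|^{-1}$, and letting $i\to\infty$ we get $\rho(Y)\le|N||p|^{1/(p-1)}\le|p|^{p/(p-1)}$.\endproof

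\section{Pulling back covers by Frobenius}\label{S3}

In this section $d=1$ and $D$ is empty. We write $B(r)$ for the open disc of radius $r$ about $0$ over $\Omega$.

\begin{lemma}\label{L4}
Let $a\in O_\Omega^\times$ and let $\phi:B(1)\to B(1)$ be given by $\phi(z)=(a+z)^p-a^p$. Let $Y$ be finite \'etale over $B(1)$, and let $B(\rho)$ be the largest disc about $0$ over which it splits. If $\rho>|p|^{p/(p-1)}$, then the largest disc about $0$ over which $\phi^*Y$ splits is $B(\rho^{1/p})$.
\end{lemma}
{\bf Proof.} For $|p|^{1/(p-1)}<r\le 1$ the map $\phi:B(r)\to B(r^p)$ is a finite \'etale Galois cover with group $\mu_p(\Omega)$. So $\phi^*Y$ splits over $B(\rho^{1/p})$, and its sections there are invariant under $\mu_p(\Omega)$. Suppose that it splits over $B(r)$ with $r>\rho^{1/p}$. As $B(r)$ is connected, the sections over $B(r)$ are invariant too. They descend and split $Y$ over $B(r^p)$, against the choice of $\rho$.\endproof

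\medskip
Let $\sigma$ be an automorphism of $\bar K$ that extends the Frobenius of $W(k)$. It is an isometry. Put $O'=\sigma^{-1}(O)$ and $X'=X\otimes_{O,\sigma^{-1}}O'$. For a function $t$ on $X$, let $t'=t\otimes1$. The relative Frobenius is the $k$-morphism $F:X'_k\to X_k$ given by $F^*t=t'^p$. We use it to identify the topological spaces of $X'_k$ and $X_k$.

Suppose that $O_1$ contains $O'$. The uniformizers of $O$ and $O'$ have the same absolute value. So both $O\to O_1/\pi O_1$ and $O'\to O_1/\pi O_1$ factor through $k$, and base change of $F$ gives a morphism
$$F_1:X'\otimes O_1/\pi O_1\longrightarrow X\otimes O_1/\pi O_1.$$
What matters is that $F_1$ is defined modulo $\pi$, however ramified $O_1$ may be.

\begin{prop}\label{P2}
Let $Y$ be a cover of degree $n$ with $|\pi|\le\rho(Y)<1$. Then there are a smooth projective curve $Z$ over $O'$ with connected fibres and a finite \'etale morphism $Y'\to Z_{\bar K}$ of degree $n$ such that $\rho(Y')=\rho(Y)^{1/p}$. If $\rho(Y)>|\pi|$, one can take $Z=X'$.
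\end{prop}
{\bf Proof.} Choose $K_1$ such that $Y$ is defined over it and $O'\subset O_1$. Fix a closed point $x_0\in X_k$. Let $V_1=X_k\setminus\{x_0\}$, and let $V_2$ be an affine neighbourhood of $x_0$ along which $X$ has an \'etale coordinate $t$ defined over $O$. Let $\mathfrak V_j$ and $\mathfrak V'_j$ be the corresponding affine opens of the formal completions of $X_{O_1}$ and $X'_{O_1}$.

By smoothness $F_1$ lifts to a morphism $\phi_1:\mathfrak V'_1\to\mathfrak V_1$. For each $c\in O$ it has a unique lift $\phi_{2,c}:\mathfrak V'_2\to\mathfrak V_2$ under which
\begin{equation}\label{lift}
t\longmapsto t'^p+\pi c.
\end{equation}
We want to glue $\phi_1^*Y$ and $\phi_{2,c}^*Y$, and we first compare them at the generic point.

Let $\Spf R=\mathfrak V_1\cap\mathfrak V_2$, let $B$ be as in Section \ref{S2}, and let $\mathcal O'$ and $L'$ be the Gauss ring and Gauss field of $X'_{O_1}$. We view $\phi_1$ and $\phi_{2,c}$ as homomorphisms $R\to\mathcal O'$ and write $\phi_{2,0}(t)-\phi_1(t)=\pi\xi$ with $\xi\in\mathcal O'$. Let $\mathcal O'\langle z\rangle$ be the $\pi$-adic completion of $\mathcal O'[z]$, and consider
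$$\Phi:R\to\mathcal O'\langle z\rangle,\qquad \Phi(a)=\sum_i\phi_1(\partial^{[i]}a)(\pi z)^i.$$
At $z=0$ it specializes to $\phi_1$. At $z=\xi+c$ it specializes to $\phi_{2,c}$, since the two homomorphisms agree modulo $\pi$ and on $t$. For $b\in B$ we have the series
\begin{equation}\label{series}
\sum_i\partial^{[i]}b\otimes(\pi z)^i\ \in\ (B\otimes_{R,\phi_1}\mathcal O')[[z]].
\end{equation}

Suppose that $\rho(Y)>|\pi|$. By Lemma \ref{L1} the coefficients of (\ref{series}) tend to $0$. So (\ref{series}) defines a homomorphism $\Phi^*B\to\phi_1^*B$ of finite \'etale algebras over the domain $\mathcal O'\langle z\rangle[1/p]$. It is an isomorphism because it is one at $z=0$. Putting $z=\xi$, we see that $\phi_1^*Y$ and $\phi_{2,0}^*Y$ are isomorphic over $L'$. In this case we set $c=0$ and $Z=X'$, and we let $g:Z\to X'$ be the identity.

Suppose that $\rho(Y)=|\pi|$. Now the coefficients of (\ref{series}) are only bounded, and we get an isomorphism $\Phi^*B\cong\phi_1^*B$ over $\mathcal O'[[z]][1/p]$. We apply Lemma \ref{L2} to $T=\Spec\mathcal O'\langle z\rangle$, to the origin $s$, and to $I=\Isom(\Phi^*B,\phi_1^*B)$. The complement of $T_1$ in the affine line is finite and $k$ is infinite. Hence we can choose $c\in O$ such that $\xi+c$ specializes into $T_1$. Then $\phi_1^*Y$ and $\phi_{2,c}^*Y$ become isomorphic over a finite unramified extension $L''$ of $L'$.

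The residue field of $L''$ defines a finite separable morphism $Z_k\to X'_k$ of smooth connected projective curves, which may be wildly ramified. The obstructions to lifting it step by step to a flat scheme over the thickenings of $X'_k$ in $X'$ lie in $H^1(Z_k,\mathcal N)$, where $\mathcal N$ is the cokernel of its tangent map (\cite{Il}, Chapter III, Section 2). This group vanishes, as $\mathcal N$ has finite support. By Grothendieck's existence theorem we obtain a finite morphism $g:Z\to X'$ with $Z$ smooth and projective over $O'$. The Gauss field of $Z_{O_1}$ is $L''$.

In both cases $g$ is \'etale at the generic point of $Z_k$, and the two covers $Y_1=g^*\phi_1^*Y$ and $Y_2=g^*\phi_{2,c}^*Y$ are isomorphic over the Gauss field of $Z_{O_1}$. The local ring of the formal completion of $Z_{O_1}$ at its generic point is a henselian discrete valuation ring whose completion is the Gauss ring. So the isomorphism is defined over the rigid generic fibre of some dense open $W\subset g^{-1}(V_1\cap V_2)$. The opens $g^{-1}(V_1)$ and $W\cup g^{-1}(x_0)$ cover $Z_k$ and intersect in $W$. We glue $Y_1$ over the first to $Y_2$ over the second. The result is a finite \'etale cover of the rigid space attached to $Z_{K_1}$, and by rigid GAGA it is algebraic. Let $Y'$ be its base change to $\bar K$.

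The map $\phi_{2,c}\circ g$ sends generic points to generic points. By (\ref{lift}), on the residue class of a generic point it has the form considered in Lemma \ref{L4}. Since $\rho(Y)\ge|\pi|\ge|p|>|p|^{p/(p-1)}$, that lemma gives $\rho(Y')=\rho(Y)^{1/p}$.\endproof

\begin{prop}\label{P3}
Theorem \ref{T1} holds if $d=1$ and $D$ is empty.
\end{prop}
{\bf Proof.} By Proposition \ref{P1} we must exclude $|\pi|\le\rho(Y)<1$.

Suppose first that there is a cover of degree $n$ with $|\pi|<\rho(Y)<1$. The fundamental group of $X_{\bar K}$ is topologically finitely generated, so there are only finitely many such covers. Choose one with $\rho(Y)$ maximal. Proposition \ref{P2} gives a cover $Y'$ of $X'_{\bar K}$ of degree $n$ with $\rho(Y)<\rho(Y')<1$. Conjugation by $\sigma$ turns $Y'$ into a cover of $X_{\bar K}$. It preserves the generic radius by Lemma \ref{L1} (b), since $\sigma$ is an isometry. This contradicts the choice of $Y$.

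Suppose next that $\rho(Y)=|\pi|$. Proposition \ref{P2} gives a curve $Z$ over $O'$ and a cover of $Z_{\bar K}$ of generic radius $|\pi|^{1/p}$. This number lies strictly between $|\sigma^{-1}(\pi)|$ and $1$, which is impossible by the previous paragraph applied to $Z$.\endproof

\section{Covers and connections}\label{S4}

\subsection{Proofs of Theorem \ref{T1} and Corollary \ref{C1}}\label{S41}

Let $\rho(Y)\ge|\pi|$. By Proposition \ref{P1} we have to show that $\rho(Y)=1$.

Let first $d=1$. Then $D$ is a disjoint union of sections, and by adding sections we may assume that there are at least two. By Lemma \ref{L3}, the least common multiple $N$ of the ramification indices of $Y$ is prime to $p$. There is a connected abelian cover of $X_k$ of exponent $N$, \'etale over $U_k$, with ramification index $N$ at every point of $D_k$. It lifts to a cover $X^*\to X$ of the same kind, with $X^*$ smooth over $O$ (\cite{SGA1}, Expos\'e XIII, Section 2). By Abhyankar's lemma the pull back of $Y$ extends to an \'etale cover of $X^*_{\bar K}$. Its generic radius is $\rho(Y)$, so $\rho(Y)=1$ by Proposition \ref{P3}.

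Let now $d\ge2$. Let $k^\sharp$ be an algebraic closure of $k(\eta)$, and let $k^*$ be an algebraic closure of $k^\sharp(v_1,\ldots,v_d)$, where the $v_j$ are indeterminates. Put $O^\sharp=O\otimes_{W(k)}W(k^\sharp)$ and $O^*=O\otimes_{W(k)}W(k^*)$. Both rings have uniformizer $\pi$. Lift the tautological $k^\sharp$-point of $U$ to a point $x\in U(O^\sharp)$; it is generic. With $R$ and $B$ as in Lemma \ref{L1}, let $b\in B$, and let $\sum_n b_n(z)$ be the Taylor series of $b$ at a point above $x$, with $b_n$ homogeneous of degree $n$. Its coefficients are algebraic over $O^\sharp[1/p]$.

By Bertini's theorem, $d-1$ hypersurfaces of large degree cut out a smooth connected curve in $X_{k^*}$ which is transversal to $D$ and passes through the reduction of $x$ with tangent vector $v=(v_1,\ldots,v_d)$. We lift them to hypersurfaces over $O^*$ through $x$. They cut out a smooth projective curve $Z$ such that $Z\cap D$ is \'etale over $O^*$. Near $x$ it has a parametrization $z=\gamma(s)$ with $\gamma\in(sO^*[[s]])^d$ and $\gamma'(0)\equiv v$ modulo $\pi$.

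The restriction of $Y$ to $Z$ has generic radius at least $|\pi|$. By the case $d=1$ it splits over the residue class of $x$ in $Z$. Hence the coefficients of $\sum_n b_n(\gamma(s))$ have absolute value at most $|b|$. The coefficient of $s^n$ is $b_n(\gamma'(0))$ plus an $O^*$-linear combination of coefficients of $b_0,\ldots,b_{n-1}$. As the $v_j$ are algebraically independent over $k^\sharp$, the number $|b_n(\gamma'(0))|$ is the Gauss norm of $b_n$. By induction on $n$, all coefficients of all $b_n$ have absolute value at most $|b|$. So $Y$ splits over $B(x,1)$, and Theorem \ref{T1} is proved.

We turn to Corollary \ref{C1}. Let $M/L$ be the Galois extension of complete fields given by a point above $\eta$. By Epp's theorem \cite{Ep}, for $K_1$ large its ramification index is $1$. Then its inertia group $P$ is a $p$-group, and $P\ne1$ because the reduction is bad. The residue extension of $M/M^P$ is a purely inseparable extension of function fields in one variable over $k$, so it is simple. Hence $O_M=O_{M^P}[y]$ for some $y$. Let $h$ be the minimal polynomial of $y$, so that we can take $\delta=h'(y)$. Among the differences $g(y)-y$ with $g\in P\setminus\{1\}$, let $\mu$ have the smallest absolute value. The elements $g$ with $|g(y)-y|\le|\mu|$ form a non-trivial subgroup of $P$, and therefore $|\delta|\le|\mu|^{p-1}$.

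As $M^P/L$ is unramified, the coefficients of $h$ have integral Taylor series at a generic point. Let $h_z$ be the polynomial with these series as coefficients. On a closed disc $|z|\le r$ with $r<|\delta\mu|$, the polynomial $h_z(y+\mu w)/\delta\mu$ in $w$ has integral coefficients, and its reduction has $w=0$ as a simple root. By Hensel's lemma $h_z$ has an analytic root through $y$, and likewise through the conjugates of $y$. With Theorem \ref{T1} we obtain $|\pi|>\rho(Y)\ge|\delta\mu|\ge|\delta|^{p/(p-1)}$.\endproof

\subsection{Proofs of Theorem \ref{T2} and Corollary \ref{C2}}\label{S42}

A connection is integral if and only if, for some $K_1$, it has a lattice over the local ring of $X_{O_1}$ at $\eta$ which is stable under the operators $\nabla(\partial/\partial t_j)$. Subconnections of integral connections are therefore integral.

\begin{lemma}\label{L5}
{\bf (a)} An integral connection has a basis of horizontal sections over $B(x,|p|^{1/(p-1)})$ for each generic point $x$.

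{\bf (b)} If $f:Y\to U_{\bar K}$ is a cover with $\rho(Y)>|p|^{1/(p-1)}$, then $f_*\mathcal O_Y$ is integral.
\end{lemma}
{\bf Proof.} In a basis of a stable lattice, the fundamental solution matrix at $x$ and its inverse have the form $\sum_iA_iz^i/i!$ with $|A_i|\le1$. This gives (a). In (b), Lemma \ref{L1} gives $|\partial^ib|\le|i!|\,\rho(Y)^{-|i|}|b|$, and the factor in front of $|b|$ is bounded independently of $i$. So the images of a lattice under all the $\partial^i$ generate a stable lattice.\endproof

\medskip
Let $E=(f_*\mathcal O_Y\otimes V)^G$. If $Y$ has good reduction, then $f_*\mathcal O_Y\otimes V$ is integral and so is $E$.

Conversely, let $E$ be integral. As $V$ is faithful, the horizontal trivialization of $E$ over $Y$ embeds $Y$ as a closed subscheme of the frame bundle of $E$. Thus the algebra of $Y$ is locally generated by the entries of a fundamental solution matrix and of its inverse. By Lemma \ref{L5} (a) we get $\rho(Y)\ge|p|^{1/(p-1)}$. The hypothesis $e\le p-1$ says that $|p|^{1/(p-1)}\ge|\pi|$. So $Y$ has good reduction by Theorem \ref{T1}.

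In this case $\rho(Y)=1$ and $|\partial_j^ib|\le|i!||b|$. Hence $\nabla(\partial_j)$ is nilpotent on the reduction of every stable lattice of $E$. The $p$-curvature is given by the commuting operators $\nabla(\partial_j)^p$, so it is nilpotent. This proves Theorem \ref{T2}.

Corollary \ref{C2} is the case in which $K$ is the completion of the maximal unramified extension of $F_v$, $X=\mathbb P^1_O$, and $D$ is the closure of $S$. Indeed, the system is the generic fibre of a connection with finite monodromy on $U_{\bar K}$, and the condition on $A$ makes this connection integral.\endproof

\subsection{Examples which show that the bounds are optimal}\label{S43}

\begin{prop}\label{P4}
Let $e\ge1$, let $\pi^e=p$, and let $O=W(k)[\pi]$.

\medskip
{\bf (a)} For each power $q>1$ of $p$ there are a projective abelian scheme $X$ over $O$ and a connected abelian \'etale cover $Y$ of $X_{\bar K}$ with $\rho(Y)=|\pi|^{q/(q-1)}$.

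{\bf (b)} If $e\ge p$, then on one of these schemes there is an integral connection with finite monodromy whose monodromy cover has bad reduction.
\end{prop}
{\bf Proof.} Let $E\subset K$ be the field generated by $W(\mathbb F_q)$ and $\pi$. Let $\Gamma$ be the Lubin--Tate group of $E$ over $O$ with $[\pi](T)=\pi T+T^q$. We first construct a projective abelian scheme $A$ over $O$ whose $p$-divisible group is $\Gamma\times\Gamma^\vee$.

Take a totally real field $F^+$ with $F^+\otimes\mathbb Q_p=E$, and let $F$ be its compositum with an imaginary quadratic field in which $p$ splits. Then $F$ has two places $w,\bar w$ above $p$. Choose a CM type in which the only embedding that induces $w$ is $F\subset F_w=E\subset\bar K$. Let $A_0$ be the reduction over $k$ of an abelian variety of this type with multiplication by $O_F$, with a polarization compatible with $F$. Both $A_0[w^\infty]$ and the dual of $A_0[\bar w^\infty]$ are one-dimensional formal $O_E$-modules of relative height $1$, hence isomorphic to $\Gamma_k$. On $p$-divisible groups the polarization is then given by an element of $\End_{O_E}(\Gamma_k)=O_E$, so it lifts to $\Gamma\times\Gamma^\vee$. The Serre--Tate theorem and Grothendieck's algebraization theorem produce $A$.

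Put $X=A/\Gamma[\pi]$ and $Y=A_{\bar K}$. Translation by a point of $X(O_\Omega)$ preserves radii and lifts to $Y$. So $\rho(Y)$ can be computed at the origin, where the cover is the product of $[\pi]$ with an identity map. After rescaling the source by a $(q-1)$-th root of $\pi$ and the target by the $q$-th power of this root, $[\pi]$ becomes $S\mapsto S+S^q$. This map splits over the open unit disc and is connected over the closed unit disc. This proves (a).

If $e\ge p$ and $q=p^2$, then
$$\frac{q}{e(q-1)}\le\frac{p}{p^2-1}<\frac1{p-1}.$$
So $|p|^{1/(p-1)}<\rho(Y)<1$. The direct image of $\mathcal O_Y$ is integral by Lemma \ref{L5} (b), and its monodromy cover $Y$ has bad reduction. This proves (b).\endproof

\section{Good reduction of abelian schemes}\label{S5}

For an abelian scheme $A$ over $U_{\bar K}$ and an integer $N\ge3$ prime to $p$, let $Y_N$ be the cover that parametrizes the bases of $A[N]$.

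\begin{prop}\label{P5}
Let $x$ be a generic point and let $0<r\le1$. If the Gauss--Manin connection of $A$ has a basis of horizontal sections over $B(x,r)$, then $Y_N$ splits over $B(x,r)$.
\end{prop}
{\bf Proof.} Let $A$ be defined over $K_1$. A point $y$ of $Y_N$ above $x$ determines a finite Galois extension $M$ of the Gauss field $L$ inside $\Omega$. By Epp's theorem \cite{Ep} we can enlarge $K_1$ so that $M/L$ has ramification index $1$. The normalization of $U_{O_1}$ in $Y_N$ is then smooth over $O_1$ at the reduction of $y$. The inertia group $P$ of $M/L$ is a $p$-group which acts faithfully on $A[N]$. The residue class $\mathbb D$ of $y$ is an open unit polydisc, and $\mathbb D\to B(x,1)$ is a Galois cover with group $P$.

Let $\mathbb D'$ be the connected component through $y$ of the preimage of $B(x,r)$, and let $H\subset P$ be its stabilizer. We have to show that $H=1$.

By Raynaud's criterion (\cite{SGA7}, Expos\'e IX, Proposition 4.7), $A_M$ has semistable reduction. We use its uniformization $A_M^{\rm an}=\mathcal G_M^{\rm an}/\Lambda$. Here $\mathcal G$ is an extension of an abelian scheme $\mathcal B$ by a torus $\mathcal T$ over $O_M$, and $\Lambda$ is a lattice. These data are functorial, so $P$ acts on them. In particular $P$ acts by automorphisms on the geometric special fibres $\mathcal T_0$ and $\mathcal B_0$. We need two standard facts.

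\medskip
{\bf (i)} Pull back is a horizontal surjection $H^1_{\rm dR}(A_M)\to H^1_{\rm dR}(\mathcal G_M)$. As a connection, the target is an extension of $H^1_{\rm dR}(\mathcal T_M)$ by $H^1_{\rm dR}(\mathcal B_M)$ (see \cite{FC}, Chapter III, and \cite{CI}).

\smallskip
{\bf (ii)} The last two connections are trivial over $\mathbb D$. Their spaces of horizontal sections are $X^*(\mathcal T_0)\otimes\Omega$ and $H^1_{\rm crys}(\mathcal B_0)\otimes\Omega$, functorially and hence $P$-equivariantly. For the torus this is clear, and for $\mathcal B$ it is the comparison of Berthelot and Ogus \cite{BO}.

\medskip
As $\mathbb D'$ is connected, all horizontal sections of $H^1_{\rm dR}(A)$ over $\mathbb D'$ come from $B(x,r)$. So $H$ fixes them. By (i), the two spaces in (ii) are $H$-equivariant subquotients of this space of sections. Automorphisms of $\mathcal T_0$ and $\mathcal B_0$ act faithfully on characters and on crystalline cohomology, respectively. Therefore $H$ acts trivially on $\mathcal T_0$ and on $\mathcal B_0$. It acts trivially on $\Lambda$ too, since a polarization of $A_L$ embeds $\Lambda$ equivariantly in $X^*(\mathcal T_0)$.

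The group $A[N]$ has a filtration with quotients $\mathcal T[N]$, $\mathcal B[N]$ and $\Lambda/N\Lambda$, and $H$ acts trivially on each of them. Since $H$ is a $p$-group and $N$ is prime to $p$, it acts trivially on $A[N]$. Thus $H=1$.\endproof

\bigskip\noindent
{\bf Proof of Theorem \ref{T3}.} If $A$ extends to $U$, then $A_u$ has good reduction, and the de Rham cohomology of the extension gives a stable lattice.

Conversely, suppose that both conditions hold. Let $N\ge3$ be prime to $p$. Lemma \ref{L5} (a) and Proposition \ref{P5} give
$$\rho(Y_N)\ge|p|^{1/(p-1)}\ge|\pi|.$$
By Theorem \ref{T1} there is a finite Galois extension $K_1/K$ such that the normalization $\mathcal Y$ of $U_{O_1}$ in $Y_N$ is \'etale over $U_{O_1}$.

As $Y_N$ is defined over $K$, the group $\Gal(K_1/K)$ acts on $\mathcal Y$. It acts on $\mathcal Y_k$ by automorphisms over $U_k$. The points of $Y_N$ above $u$ are $K$-rational, because $A_u$ has good reduction and $k$ is algebraically closed. So the action on $\mathcal Y_k$ is trivial on one fibre, and hence trivial, as $U_k$ is connected.

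Specialization identifies the geometric fibre of $Y_N$ over the Gauss field of $X$ with the geometric fibre of $\mathcal Y_k$ over $\eta$. Under this identification the inertia group at $\eta$ acts through the action of $\Gal(K_1/K)$ just considered. Therefore $A[N]$ is unramified at the point $\eta$ of $U$, for all $N$ as above. By the N\'eron--Ogg--Shafarevich criterion (\cite{BLR}, Section 7.4, Theorem 5), $A$ extends to an abelian scheme over an open subscheme of $U$ that contains $U_K$ and $\eta$.

Finally, by \cite{VZ}, Corollary 5, if a scheme is smooth over a discrete valuation ring of mixed characteristic with $e\le p-1$, then every abelian scheme over such an open subscheme extends to the whole scheme. So $A$ extends to $U$.\endproof

\bigskip\noindent
{\bf Remark.} The condition on the Gauss--Manin connection cannot be dropped. Let $O=W(k)[\zeta_p]$, so that $e=p-1$. Let $\mathcal E$ be an elliptic curve over $O$ with ordinary reduction, and put $U=X=\mathcal E/\mu_p$. The \'etale cover $\mathcal E_K\to X_K$ has bad reduction and is split above the origin. Let $A$ be the Weil restriction along this cover of a constant elliptic curve with good reduction. The fibre of $A$ at the origin has good reduction. But $A[N]$ is ramified at $\eta$, so $A$ does not extend to $X$.

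\begin{thebibliography}{SGA7}

\bibitem[AS]{AS} A. Abbes and T. Saito, {\it Ramification and cleanliness}, Tohoku Math. J. {\bf 63} (2011), 775--853.

\bibitem[BO]{BO} P. Berthelot and A. Ogus, {\it $F$-isocrystals and de Rham cohomology. I}, Invent. Math. {\bf 72} (1983), 159--199.

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, and M. Raynaud, {\it N\'eron models}, Springer, 1990.

\bibitem[CD]{CD} G. Christol and B. Dwork, {\it Modules diff\'erentiels sur des couronnes}, Ann. Inst. Fourier {\bf 44} (1994), 663--701.

\bibitem[CI]{CI} R. Coleman and A. Iovita, {\it The Frobenius and monodromy operators for curves and abelian varieties}, Duke Math. J. {\bf 97} (1999), 171--215.

\bibitem[Du]{Du} Z. Duan, {\it Rigidity of good reduction in families of curves}, arXiv:2611.35923.

\bibitem[DR]{DR} B. Dwork and P. Robba, {\it On natural radii of $p$-adic convergence}, Trans. Amer. Math. Soc. {\bf 256} (1979), 199--213.

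\bibitem[Ep]{Ep} H. Epp, {\it Eliminating wild ramification}, Invent. Math. {\bf 19} (1973), 235--249.

\bibitem[EG]{EG} H. Esnault and M. Groechenig, {\it Rigid connections and $F$-isocrystals}, Acta Math. {\bf 225} (2020), 103--158.

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, {\it Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Ga]{Ga} F. Gatine, {\it Pointwise to global good reduction problems}, arXiv:2610.36291.

\bibitem[Il]{Il} L. Illusie, {\it Complexe cotangent et d\'eformations I}, Lecture Notes in Math. {\bf 239}, Springer, 1971.

\bibitem[Ka]{Ka} N. Katz, {\it Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. {\bf 18} (1972), 1--118.

\bibitem[Ob]{Ob} A. Obus, {\it Good reduction of three-point Galois covers}, Algebr. Geom. {\bf 4} (2017), 247--262.

\bibitem[Ra]{Ra} M. Raynaud, {\it Sp\'ecialisation des rev\^etements en caract\'eristique $p>0$}, Ann. Sci. \'Ecole Norm. Sup. {\bf 32} (1999), 87--126.

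\bibitem[SGA1]{SGA1} A. Grothendieck, {\it Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. {\bf 224}, Springer, 1971.

\bibitem[SGA7]{SGA7} A. Grothendieck, {\it Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. {\bf 288}, Springer, 1972.

\bibitem[VZ]{VZ} A. Vasiu and T. Zink, {\it Purity results for $p$-divisible groups and abelian schemes over regular bases of mixed characteristic}, Doc. Math. {\bf 15} (2010), 571--599.

\bibitem[We]{We} S. Wewers, {\it Three point covers with bad reduction}, J. Amer. Math. Soc. {\bf 16} (2003), 991--1032.

\end{thebibliography}

\end{document}
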